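\documentclass[11pt,oneside,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Oscillating solitons for the critical wave equation]
{Oscillating sign-changing solitons for the energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: We consider solutions of
$$\pa_t^2u-\Delta u=|u|^{\frac4{n-2}}u,\qquad x\in\R^n,$$
that stay bounded in the energy space. For $n=3,4,5$ we construct a global
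solution made of a free wave and one soliton whose profile has no limit. The
profile sweeps, infinitely many times, a continuum of stationary states that
are not related by symmetries of the equation. For $n=3$ we obtain the same
behavior at a finite blow-up time. Hence the soliton resolution conjecture,
in its usual form with fixed profiles, is false for nonradial solutions.
The basic cell is a non-degenerate sign-changing solution of the Yamabe
equation, and the quantity that oscillates is its Kelvin parameter.

\section{Introduction}

Let $n\in\{3,4,5\}$, $p=\frac{n+2}{n-2}$ and $f(u)=|u|^{p-1}u$. This paper
concerns the asymptotic behavior of solutions to
\begin{equation}\label{W}
\Box u:=\pa_t^2u-\Delta u=f(u),\qquad
\vec u=(u,\pa_tu)\in\HH:=\dot H^1(\R^n)\times L^2(\R^n).
\end{equation}
Solutions are continuous in $\HH$ and belong to $L^p_tL^{2p}_x$ locally in
time. See \cite{KM} for the Cauchy theory.

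The stationary states are the nonzero solutions of
\begin{equation}\label{Y}
\Delta Q+f(Q)=0,\qquad Q\in\dot H^1(\R^n).
\end{equation}
A Lorentz transformation with velocity $\ell$, $|\ell|<1$, turns $Q$ into a
traveling wave $Q_\ell$. Let $u$ be a solution that is bounded in $\HH$ up to
its maximal time $T_+$. The {\it soliton resolution conjecture}, see
\cite{Du,DJKM}, predicts that there are finitely many traveling waves
$Q^j_{\ell_j}$ and parameters $\la_j(t)>0$, $x_j(t)\in\R^n$ such that
\begin{equation}\label{SR}
\vec u(t)=\vec v(t)+\sum_{j=1}^J
\Big(\la_j^{-\frac{n-2}2}Q^j_{\ell_j},\ \la_j^{-\frac n2}\pa_tQ^j_{\ell_j}\Big)
\Big(0,\frac{\cdot-x_j}{\la_j}\Big)+o_\HH(1)\quad\text{as }t\to T_+ ,
\end{equation}
with $\la_i/\la_j+\la_j/\la_i+|x_i-x_j|/\la_i\to\infty$ for $i\ne j$. Here
$\vec v$ is a free wave of finite energy if $T_+=\infty$, and a fixed element
of $\HH$ if $T_+<\infty$.

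For radial solutions this is a theorem, due to Duyckaerts, Kenig and Merle
\cite{DKM1} when $n=3$, and to \cite{DKM3,DKMM,JL} in the other dimensions.
Without symmetry, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} proved
\eqref{SR} for $n=3,4,5$ along a sequence of times. Their result leaves open
whether the same profiles describe the solution at all times.

Many solutions are known whose profile is the positive solution of \eqref{Y}.
They blow up in finite time in \cite{KST,HR,Je} and are global in
\cite{DK,Pi}. Their scale may oscillate \cite{DHKS,Pi}, which is compatible
with \eqref{SR}. The same is true of the multi-solitons with sign-changing
profiles found by Yuan \cite{Y1,Y2}.

Our starting point is that \eqref{Y} has more invariances than \eqref{W}. It
is preserved by the whole M\"obius group, and in particular by the Kelvin
transform $Q^*(x)=|x|^{2-n}Q(x/|x|^2)$. Following \cite{DKM2}, $Q$ is called
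{\it non-degenerate} if the kernel of $-\Delta-f'(Q)$ in $\dot H^1$ is the
tangent space to the M\"obius orbit of $Q$. For every large integer $k$,
del Pino, Musso, Pacard and Pistoia \cite{dmpp} constructed a {\it crown}
solution $Q$ of \eqref{Y}, made of one positive bubble and $k$ negative ones.
We use the following facts about it, for $k$ large.
\begin{itemize}
\item[(Q1)] $Q$ is even in $x_2,\dots,x_n$ and changes sign on the $x_1$-axis
\cite{dmpp}.
\item[(Q2)] $Q$ is non-degenerate if $3\le n\le48$ (Musso and Wei \cite{MW1}).
\item[(Q3)] If $n=3$, then $\nabla Q\neq0$ at every zero of $Q$ (Sun, Wei and
Yang \cite[Theorem 2.1]{SWY}).
\end{itemize}

In \cite{MW2}, Musso and Wei glued crowns to solve a slightly supercritical
elliptic problem. They treated the Kelvin transforms as additional parameters,
and observed that these parameters enter the interaction through the far field
of the cell. We call
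$$\mathfrak q(P)=\lim_{|x|\to\infty}|x|^{n-2}P(x)=P^*(0)$$
the {\it charge} of a stationary state $P$. Their observation amounts to the
formula
\begin{equation}\label{charge}
\mathfrak q(P)=\la^{\frac{n-2}2}Q(a)\qquad\text{for}\qquad
P(x)=\frac{\la^{\frac{n-2}2}}{|x-\xi|^{n-2}}\,
Q\Big(a+\la\frac{x-\xi}{|x-\xi|^2}\Big).
\end{equation}
We use this idea dynamically. Long waves act on a soliton through its charge,
and a wave of finite energy can make the charge change sign infinitely often.
By \eqref{charge}, the Kelvin parameter $a$ must then go back and forth across
the nodal set of $Q$.

\begin{theorem}\label{T1}
Let $n\in\{3,4,5\}$ and let $Q$ be a non-degenerate sign-changing solution of
\eqref{Y}, for instance a crown. There is a $C^1$ arc
$(\mathcal Q_q)_{|q|\le\ve_0}$ of M\"obius transforms of $Q$, with
$\mathfrak q(\mathcal Q_q)=q$, that has the following property. For every
$\ve\in(0,\ve_0]$ there are a solution $u$ of \eqref{W} on an interval
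$[t_0,\infty)$ and a free wave $u_L$ of finite energy such that
$$\lim_{t\to\infty}\big\|\vec u(t)-\vec u_L(t)-(\mathcal Q_{q(t)},0)\big\|_\HH=0,
\qquad q(t)=\ve\sin(\log\log t).$$
\end{theorem}

\begin{theorem}\label{T2}
Let $n=3$ and let $Q$ be a crown with $k$ large. There are $\ve_0,\nu_0>0$ such
that the following holds for $\ve\in[0,\ve_0]$ and $\nu\ge\nu_0$. There exist a
smooth $2\pi$-periodic family $(\mathcal P_\tau)_{\tau\in\R}$ of M\"obius
transforms of $Q$ with $\mathfrak q(\mathcal P_\tau)=\ve\sin\tau$, a solution
$u$ of \eqref{W} on an interval $[-t_1,0)$, and $\vec v\in\HH$, such that
$$\lim_{t\uparrow0}\Big\|\vec u(t)-\vec v-
\Big(\la^{-\frac12}\mathcal P_{\log\la}\big(\tfrac{\cdot}{\la}\big),0\Big)
\Big\|_\HH=0,\qquad \la=|t|^\nu .$$
If $\ve=0$, then $\mathcal P_\tau$ does not depend on $\tau$.
\end{theorem}

\begin{corollary}\label{C}
The decomposition \eqref{SR} fails for some bounded solution with
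$T_+=\infty$ if $n=3,4,5$, and for some bounded solution with $T_+<\infty$ if
$n=3$. This remains true if each traveling wave may also be composed with a
time-dependent orthogonal transformation.
\end{corollary}

Thus the profiles of a sequential resolution as in \cite{DJKM} can depend on
the sequence. Our solutions do not contradict the weaker conjecture in which
the stationary states $Q^j$ are allowed to vary with $t$, and we make no claim
about it. They show that this weakening is necessary, already for a single
non-degenerate soliton. To our knowledge, Theorem \ref{T2} with $\ve=0$ is also
the first example of finite time blow-up for \eqref{W} with a sign-changing
stationary profile. Property (Q3) is used only in Theorem \ref{T2}.

Let us mention some related work. Engelstein and Mendelson \cite{EM} proved
non-uniqueness of bubbles for wave maps into a specially designed target.
Crowns appear as blow-up profiles for the heat equation in \cite{dMWZ}.
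Inversion at a zero of $Q$ is used in \cite{Y2,SWY} to gain decay. Our
alternation of elliptic and hyperbolic corrections goes back to \cite{KST}.
Backward energy estimates around a modulated soliton are used in
\cite{Je,Y1,Ka}, and the topological choice of the unstable components is that
of \cite{CMM}.

Section \ref{cell} describes the M\"obius orbit of $Q$ near a state of zero
charge. In Section \ref{first} we determine the motion of the parameters.
Section \ref{scheme} reduces the results to three propositions, which are
proved in the remaining sections.

\section{The basic cell and its charge}\label{cell}

We write $\jb{y}=(1+|y|^2)^{1/2}$, $\langle g,h\rangle=\int gh$ and
$\Lambda=\frac{n-2}2+y\cdot\nabla$. Repeated indices are summed. We fix a smooth
radial cut-off $\chi$, equal to $1$ for $|y|\le2$ and supported in $|y|<3$.

A solution of \eqref{Y} lifts to a bounded solution of the Yamabe equation on
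$S^n$. By Schauder theory the lift is $C^4$, and it is smooth if $n=3$. The
M\"obius group acts isometrically on $\dot H^1$ and preserves the energy. Hence
non-degeneracy, nullity and Morse index are constant along an orbit.

Let $\BB\subset\R^{1+m}$ be a small closed ball centered at $0$. A {\it chart}
is a family $Q_A$, $A=(A^0,\dots,A^m)\in\BB$, of M\"obius transforms of $Q$
such that
\begin{itemize}
\item[(i)] $Q_A(y)$ and $Q_A^*(y)$ are $C^4$ in $(A,y)\in\BB\times\R^n$;
\item[(ii)] $\mathfrak q(Q_A)=A^0$;
\item[(iii)] the functions $Z_j(A)=\pa_{A^j}Q_A$, $0\le j\le m$, are a basis of
the kernel of $L_A=-\Delta-f'(Q_A)$ in $\dot H^1$.
\end{itemize}
Taylor's formula for $Q_A^*$ at the origin gives
\begin{equation}\label{tail}
\big|(y\cdot\nabla)^i\pa_A^\alpha\big(Q_A-A^0|y|^{2-n}\big)\big|\le C|y|^{1-n},
\qquad |y|\ge1,\quad i+|\alpha|\le3 .
\end{equation}
Thus $Z_1,\dots,Z_m$ and all the derivatives $\pa_AZ_j$ belong to $L^2$, while
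$Z_0$ does so only if $n=5$. This is the reason for taking the charge as a
coordinate. By the divergence theorem,
\begin{equation}\label{flux}
\int f'(Q_A)Z_j=-\int\Delta Z_j=(n-2)|S^{n-1}|\,\delta_{j0}.
\end{equation}

\begin{lemma}\label{chart}
Every non-degenerate sign-changing $Q$ admits a chart.
\end{lemma}

\begin{proof}
Take a ball in $\{Q>0\}$ that touches $\{Q=0\}$ at a point $a$. By Hopf's
lemma, $\nabla Q(a)\ne0$. Let $P=(Q(a+\cdot))^*$, so that $\mathfrak q(P)=0$.
Choose one-parameter subgroups whose generators, applied to $P$, form a basis
of the tangent space to the orbit. Their compositions give a family satisfying
(i) and (iii). Moving $a$ in the direction $\nabla Q(a)$ shows that
$d\mathfrak q\neq0$ on this tangent space. So $\mathfrak q$ can be taken as the
first coordinate.
\end{proof}

For Theorem \ref{T2} we work throughout with functions that are even in $y_2$
and $y_3$. In that case (iii), and every other spectral statement, refers to
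this class.

\begin{lemma}\label{chart3}
Let $n=3$ and let $Q$ be a crown with $k$ large. In the even class there is a
smooth chart with $m=2$ and the following properties.
\begin{itemize}
\item[(a)] $Q_{(0,0,\xi)}=P_0(\cdot-\xi\mathbf e_1)$, where
$\langle\Lambda P_0,\pa_1P_0\rangle=0$.
\item[(b)] The elements of $\ker L_A$ that are $o(|y|^{-2})$ are the multiples
of a function $Z_A^\sharp=O(|y|^{-3})$. It depends smoothly on $A$, and equals
$-\pa_1Q_A$ if $A=(0,0,\xi)$.
\item[(c)] No nonzero element of $\ker L_A$ is $o(|y|^{-3})$.
\end{itemize}
\end{lemma}

\begin{proof}
By (Q1) and (Q3), $Q$ has a zero on the $x_1$-axis at which
$d:=\pa_1Q\neq0$. For $q$ small let $a(q)$ be the nearby point of the axis with
$Q(a(q))=q$. Put $P_q=(Q(a(q)+\cdot))^*$. Then
$$P_0=d\,y_1|y|^{-3}+O(|y|^{-3}).$$
Translating $P_0$ by $X\mathbf e_1$ adds $X\|\pa_1P_0\|_2^2$ to
$\langle\Lambda P_0,\pa_1P_0\rangle$. We translate all the $P_q$ by the amount
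that makes this product zero, and define
$$Q_A(y)=e^{-A^1/2}P_q\big(e^{-A^1}(y-A^2\mathbf e_1)\big),\qquad
q=e^{-A^1/2}A^0 .$$
Properties (i), (ii) and (a) hold. At $A=0$ the leading terms of
$Z_0,Z_1,Z_2$ at infinity are
$$|y|^{-1},\qquad \tfrac32d\,y_1|y|^{-3},\qquad -d\,\pa_1(y_1|y|^{-3}).$$
Hence the matrix $(\pa_1^iZ_j^*(0))_{0\le i,j\le2}$ is triangular and
invertible at $A=0$, and it remains invertible for small $A$.

The conformal Killing fields that commute with both reflections form a space
of dimension three. By (Q2), the even kernel therefore has dimension at most
three, and (iii) follows. For an even element $Z$ of the kernel,
$Z=o(|y|^{-2})$ means $Z^*(0)=\pa_1Z^*(0)=0$. If $Z=o(|y|^{-3})$, then also
$\pa_1^2Z^*(0)=0$. This gives (b) and (c).
\end{proof}

Given a chart, fix $\zeta_0,\dots,\zeta_m\in C_c^\infty$ with
$\langle Z_j(0),\zeta_i\rangle=\delta_{ij}$. We take $\BB$ so small that the
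matrix $\langle Z_j(A),\zeta_i\rangle$ stays within distance $\frac12$ of the
identity.

\begin{lemma}\label{spec}
If $\BB$ is small, there are an $L^2$-orthonormal family
$Y_A=(Y_{A,1},\dots,Y_{A,K})$ and a symmetric matrix $M_A\ge\mu_0>0$ such that
$L_AY_A=-M_A^2Y_A$ and $\langle Z_j(A),Y_A\rangle=0$. The functions $Y_A$ and
their gradients decay exponentially, uniformly in $A$. The map
$A\mapsto(M_A,Y_A)$ is $C^1$, with $Y_A$ in $H^2\cap\dot H^{-1}$. If
$h\in\dot H^1$ and $\langle h,\zeta_i\rangle=0$ for all $i$, then
\begin{equation}\label{coer}
\|\nabla h\|_2^2\le C\big(\langle L_Ah,h\rangle+2|M_A\langle h,Y_A\rangle|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
The number $K$ of negative eigenvalues of $L_A$ is the Morse index, so it is
finite and independent of $A$. Since $A\mapsto f'(Q_A)\in L^\infty$ is $C^1$,
so is the Riesz projection on the negative eigenspaces. This defines $Y_A$ and
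$M_A$, and the exponential decay is standard. The identity
$Y_A=-M_A^{-2}L_AY_A$ gives the assertion in $\dot H^{-1}$ and the
orthogonality to $Z_j$.

By the spectral theorem,
$\langle L_Ah,h\rangle+|M_A\langle h,Y_A\rangle|^2\ge0$. Thus the form on the
right of \eqref{coer} is nonnegative and vanishes only on $\ker L_A$. It is a
compact perturbation of $\|\nabla h\|_2^2$. This proves \eqref{coer} for $A=0$,
and for small $A$ by continuity.
\end{proof}

\section{First approximation and the motion of the parameters}\label{first}

\subsection*{Infinite time}
We use the chart of Lemma \ref{chart} and write $A=(q,b)$ with $b\in\R^m$. Fix
a radial $\rho\in C_c^\infty(B_1)$ with $\int\rho=1$. Set
$$\Gamma=\rho*|x|^{2-n},\qquad \Psi=\rho*\Psi_0,\qquad
\Psi_0=\frac{|x|}2,\ \ \frac{\log|x|}2,\ \ -\frac1{2|x|}\quad\text{for }n=3,4,5.$$
Then $\Gamma=|x|^{2-n}$ for $|x|\ge1$, and $|\Psi|\le C\jb{x}^{\frac{5-n}2}$.

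We prescribe $q(t)=\ve\sin(\log\log t)$. Given a path $\bar A=(q,b)$ and a
function $\beta(t)$, let
\begin{equation}\label{F}
F=\pa_t^2\big(Q_{\bar A}-q\Gamma\big)-f'(Q_{\bar A})(\ddot q\,\Psi+\beta).
\end{equation}
This will be the main error after adding to $Q_{\bar A}$ a wave that is close
to $\ddot q\,\Psi+\beta$ for $|x|\ll t$. We choose $b$ and $\beta$ to make $F$
orthogonal to the kernel. The path stays in the chart because
$\int^\infty t\dot q^2\,dt<\infty$, although $\int^\infty|\dot q|\,dt=\infty$.

By \eqref{tail}, $FZ_j=O(|x|^{-n-1})$, except if $n=3$ and $j=0$. In that case
there is an additional term of degree $-3$. It is odd, since it comes from the
linear part of $Q_A^*$ at the origin. We therefore understand
$\langle F,Z_j\rangle$ as a limit of integrals over centered balls. The same
remarks apply after one differentiation in $A$.

\begin{lemma}\label{ode}
There are $\ve_0>0$ and a $C^1$ map $\varphi:[-\ve_0,\ve_0]\to\R^m$ such that
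the following holds for $\ve\le\ve_0$. For $t$ large there exist $b\in C^3$ and
$\beta\in C^1$ with $\bar A\in\frac12\BB$,
$$\langle F,Z_j(\bar A)\rangle=0\quad(0\le j\le m),\qquad
b(t)-\varphi(q(t))\to0,$$
and
\begin{equation}\label{slow}
\sum_{i=1}^3t^i|\pa_t^i\bar A|+t^2|\beta|+t^3|\dot\beta|\le\frac C{\log t}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{flux}, $\beta$ does not appear in the conditions with $j\ge1$. The
Gram matrix of $Z_1,\dots,Z_m$ in $L^2$ is invertible, so these conditions read
\begin{equation}\label{odeb}
\ddot b=V(\bar A)\,\ddot q+B(\bar A)[\dot{\bar A},\dot{\bar A}],
\end{equation}
with $V$ and the bilinear map $B$ of class $C^1$ on $\BB$.

Let $\Phi(q,z)$ solve $\pa_q\Phi=V(q,\Phi)$, $\Phi(0,z)=z$, and put
$\varphi(q)=\Phi(q,0)$. Define $z(t)$ and $\varpi(t)$ by
$$b=\Phi(q,z),\qquad \varpi=\dot b-V(\bar A)\dot q .$$
As long as $(q,z)$ is small, \eqref{odeb} gives
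$$|\dot z|\le C|\varpi|,\qquad |\dot\varpi|\le C(\dot q^2+|\varpi|^2).$$
Solve \eqref{odeb} backwards from $t=T$ with $z=\varpi=0$. We have
$|\dot q|\le(t\log t)^{-1}$. While $|\varpi|\le(t\log t)^{-1}$, integration
yields
$$|\varpi|\le\frac C{t\log^2t},\qquad |z|\le\frac C{\log t}.$$
So these bounds hold on $[t_0,T]$, with $t_0$ independent of $T$. Letting
$T\to\infty$ along a subsequence, we obtain $b$. The bounds on its higher
derivatives follow from \eqref{odeb}.

By \eqref{flux}, the condition with $j=0$ determines $\beta$. It is a linear
combination of the $\ddot{\bar A}^i$ and the $\dot{\bar A}^i\dot{\bar A}^j$,
with coefficients that are $C^1$ functions of $\bar A$. This gives
\eqref{slow}.
\end{proof}

\subsection*{Finite time}
Let $n=3$ and use the chart of Lemma \ref{chart3}. We reverse time, so that the
singularity is approached as $t\downarrow0$. For $\nu\ge2$ put
$$\la=t^\nu,\qquad \tau=\log\la,\qquad y=x/\la,\qquad
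\mathcal T=\pa_\tau-\Lambda .$$
For $u=\la^{-1/2}U(\tau,y)$, equation \eqref{W} becomes
\begin{equation}\label{inner}
\dot\la^2\,\mathcal T\big(\mathcal T-\tfrac1\nu\big)U=\Delta U+U^5 .
\end{equation}
Our first approximation is $u_0=\la^{-1/2}U_0$, where
$$U_0=Q_{\bar A(\tau)},\qquad \bar A(\tau)=(\ve\sin\tau,\,0,\,\xi(\tau)).$$

\begin{lemma}\label{per}
There are $\ve_0,C>0$ such that for $0\le\ve\le\ve_0$ and $\nu\ge2$ there is a
smooth $2\pi$-periodic function $\xi$ with $\|\xi\|_{C^2}\le C\ve$,
$\bar A\in\frac12\BB$ and
\begin{equation}\label{solv}
\big\langle\mathcal T(\mathcal T-\tfrac1\nu)U_0,\ Z^\sharp_{\bar A}\big\rangle=0
\quad\text{for all }\tau .
\end{equation}
\end{lemma}

\begin{proof}
The integrand is $O(\jb{y}^{-4})$. The left side of \eqref{solv} is thus a
smooth function of $(\xi,\ve,\frac1\nu)\in C^2_{\rm per}\times\R\times[0,\frac12]$,
for $(\xi,\ve)$ small, with values in $C^0_{\rm per}$.

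Let $\ve=0$. Then $u_0=\la^{-1/2}P_0((x-X\mathbf e_1)/\la)$ with $X=\la\xi$.
By Lemma \ref{chart3}(a),
$$-\langle\pa_t^2u_0,\pa_1u_0\rangle
=-\frac d{dt}\langle\pa_tu_0,\pa_1u_0\rangle=\ddot X\,\|\pa_1P_0\|_2^2 .$$
By Lemma \ref{chart3}(b), the left side of \eqref{solv} is therefore
$$\|\pa_1P_0\|_2^2\,(\pa_\tau+1)\big(\pa_\tau+1-\tfrac1\nu\big)\xi .$$
This operator is invertible from $C^2_{\rm per}$ to $C^0_{\rm per}$, uniformly
in $\nu\ge2$. The implicit function theorem gives $\xi$. It is smooth because
it solves a regular second order differential equation.
\end{proof}

\section{Scheme of the proof}\label{scheme}

In both theorems we look for $u=\bar u+g$, where $\bar u$ solves \eqref{W} up
to an error $e$. The equation for $g$ is
\begin{equation}\label{g}
\Box g=f(\bar u+g)-f(\bar u)-e .
\end{equation}
We treat the two cases together by means of a time $s\to\infty$ such that
$|dt|=\la\,ds$ and $\la$ is a constant multiple of $s^{-\kappa}$:
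$$\la=1,\quad s=t,\quad\kappa=0,\qquad\text{or}\qquad
\la=t^\nu,\quad s=\frac{t^{1-\nu}}{\nu-1},\quad\kappa=\frac\nu{\nu-1}.$$
A prime denotes $d/ds$. Define $W$ and $E$ by
$$\la^{\frac{n-2}2}\bar u(t,\la y)=Q_{\bar A(s)}(y)+W(s,y),\qquad
\la^{\frac{n+2}2}e(t,\la y)=E(s,y).$$
Given $\eta>0$ and $N>1$, we say that $(\bar u,e)$ is {\it of type $(\eta,N)$}
if the following hold for $s$ large.
\begin{itemize}
\item[(H1)] $\bar A$ is $C^2$, takes values in $\frac12\BB$, and
$$\kappa+s|\bar A'|+s^2|\bar A''|+s^2\|\jb{y}^{-4}W\|_2\le\eta .$$
\item[(H2)] $|W|\le C\jb{y}^{\frac{5-n}2}(s+|y|)^{-2+\delta}$, where
$\delta=\frac1{100}$ and $C$ is some constant.
\item[(H3)] $E=E_1+E_2$, where $E_2=0$ if $\kappa\ne0$,
$\|E_2\|_2=o(s^{-2})$, and
$$s\|E_1\|_2+\|\jb{y}E_2\|_2+s\|\jb{y}\pa_sE_2\|_2
+s\max_j|\langle E_2,Z_j(\bar A)\rangle|=o(s^{-N}).$$
\end{itemize}
Direct integration of (H2), for $n=3,4,5$, gives
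\begin{align}
\big\||W|^p+\jb{y}^{n-6}W^2+\jb{y}^{2-n}|W|^{p-1}\big\|_2&=O(s^{-2.14}),
\label{W2}\\
\big\|\jb{y}^{n-6}|W|+|W|^{p-1}\big\|_n&=O(s^{-3/2}).\label{Wn}
\end{align}
The worst term in \eqref{W2} is $|W|^p$ for $n=5$, with exponent
$\frac52-\frac73(2-\delta)$. The weight $\jb{y}^{n-6}$ is a bound for
$|f''(Q_A)|$, up to a constant.

\begin{proposition}\label{P1}
Let $\bar A$ be the path of Lemma \ref{ode}. There are a function $\bar u$ and
a free wave $u_L$ of finite energy such that
$$\vec{\bar u}(t)-\vec u_L(t)-(Q_{\bar A(t)},0)\to0\quad\text{in }\HH,$$
and $(\bar u,\Box\bar u-f(\bar u))$ is of type $(\eta,\frac{11}{10})$ for every
$\eta>0$.
\end{proposition}

\begin{proposition}\label{P2}
Let $u_0$ be given by Lemma \ref{per}. There is $\eta$, depending only on the
chart, such that the following holds for every integer $N\ge2$ and every
$\nu\ge\nu_0(N)$. For small $t>0$ there are a $C^2$ function $u_*$ on
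$\{|x|\le3t\}$ and a function $e$ such that
\begin{itemize}
\item[(a)] $\Box u_*-u_*^5=e$ for $|x|\le2t$;
\item[(b)] $(\bar u,e)$ is of type $(\eta,N)$, where
$\bar u=u_0+\chi(x/t)(u_*-u_0)$;
\item[(c)] the function $\hat u=\chi(x/t)u_*$ satisfies
$\vec{\hat u}(t)-(u_0(t),0)\to0$ in $\HH$ as $t\to0$, and $\hat u$,
$\Box\hat u$ are bounded on $\{|x|\ge2t\}$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{P3}
There is $\eta_0>0$, depending only on the chart, with the following property.
If $(\bar u,e)$ is of type $(\eta,N)$ and $\eta\le\eta_0(N-1)$, then \eqref{g}
has a solution for all large $s$ such that
$$\|\vec g(t(s))\|_\HH+\|g\|_{L^p(I_s;L^{2p})}=O(s^{1-N}).$$
Here $I_s$ is the interval with endpoints $t(s)$ and $t(s+1)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Set $\mathcal Q_q=Q_{(q,\varphi(q))}$. Take $\bar u$ from Proposition \ref{P1}
and $g$ from Proposition \ref{P3}, with $\eta=\eta_0/10$. Then $u=\bar u+g$
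solves \eqref{W}. It has the stated behavior because
$b-\varphi(q)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Set $\mathcal P_\tau=Q_{\bar A(\tau)}$. With $\eta$ from Proposition \ref{P2},
fix an integer $N\ge2$ such that $\eta\le\eta_0(N-1)$, and let
$\nu\ge\nu_0(N)$. Take $g$ from Proposition \ref{P3}. Summing its estimate over
integer values of $s$, we get $g\in L^5L^{10}$ up to $t=0$.

The function $\tilde u=\hat u+g$ solves \eqref{W} for $|x|<2t$. On
$D=\{|x|\ge2t\}$, the functions $u_0$, $\bar u$ and $\tilde u$ belong to
$L^5L^{10}$ up to $t=0$. Hence $\tilde e=\Box\tilde u-\tilde u^5$ is supported
in $D$ and belongs to $L^1L^2$. For $t_1$ small, Strichartz estimates and the
contraction principle give a solution on $[0,t_1]$ of
$$\Box\phi=\mathbf 1_D\big((\tilde u+\phi)^5-\tilde u^5\big)-\tilde e,\qquad
\vec\phi(t_1)=0 .$$
At a time $t\le t'$, a source supported in $\{|x|\ge2t'\}$ at time $t'$ affects
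only the set $|x|\ge t'+t\ge2t$. So $\phi$ is supported in $D$, and
$u=\tilde u+\phi$ solves \eqref{W} on $(0,t_1]\times\R^3$. Moreover
$\vec u(t)-(u_0(t),0)\to\vec\phi(0)$ in $\HH$. It remains to reverse time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $u$ be one of the above solutions, with $\ve>0$. It is bounded in $\HH$. In
Theorem \ref{T2} we have $T_+=0$, since $\vec u(t)$ has no limit in $\HH$.

The number
$$\mathcal I(P)=|\mathfrak q(P)|\,\|P\|_\infty$$
is invariant under dilations, Euclidean isometries and change of sign. It is
continuous along each of the families $(\mathcal Q_q)_{|q|\le\ve}$ and
$(\mathcal P_\tau)$, and vanishes exactly where the charge does. So it takes
infinitely many values on each family.

Suppose that \eqref{SR} holds, possibly with orthogonal transformations. Let
$P$ be any member of the relevant family, and choose times $t_i\to T_+$ at
which the profile equals $P$. Rescale by $\la(t_i)$ and pass to the weak limit
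in $\HH$ along a subsequence. Free waves tend weakly to zero as $t\to\infty$,
and so does a fixed element of $\HH$ as $\la\to0$. Thus the left side of
\eqref{SR} tends to $(P,0)$. On the right, at most one soliton has a nonzero
limit, by the orthogonality of the parameters.

It follows that $(P,0)$ is obtained from some $\vec Q^j_{\ell_j}(0)$ by a
dilation and an isometry. Since
$\pa_tQ^j_{\ell_j}=-\ell_j\cdot\nabla Q^j_{\ell_j}$, we have $\ell_j=0$, and
then $\mathcal I(P)=\mathcal I(Q^j)$. So $\mathcal I$ takes at most $J$ values
on the family, a contradiction.
\end{proof}

\section{The radiation: proof of Proposition \ref{P1}}

We take $\bar u=Q_{\bar A}+W$ with $W=w+u_L$. The term $w$ accounts for the
varying charge, and the free wave $u_L$ adjusts the value of $W$ near the
soliton. We write $r=|x|$.

\smallskip
\noindent{\it Step 1: the function $w$.} The free wave with data $(0,r^{2-n})$,
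at time $\sigma>0$, is
$$\mathcal K(\sigma,r)=\min\Big(\frac\sigma r,1\Big),\qquad
\frac{\sigma-\sqrt{(\sigma^2-r^2)_+}}{r^2},\qquad
\frac\sigma{r^3}\mathbf 1_{\sigma<r}\qquad\text{for }n=3,4,5 .$$
Define
$$w=\rho*w_0,\qquad
w_0(t,x)=-\int_0^\infty\ddot q(t+\sigma)\mathcal K(\sigma,r)\,d\sigma .$$
By Duhamel's formula, $\Box w=-\ddot q\,\Gamma$. After an integration by parts,
the Fourier transforms of $w$ and of $\pa_tw+\dot q\Gamma$ at the frequency
$\theta$ are
$$\hat\Gamma(\theta)\int_0^\infty\dot q(t+\sigma)\cos(\sigma|\theta|)\,d\sigma,
\qquad
|\theta|\hat\Gamma(\theta)\int_0^\infty\dot q(t+\sigma)\sin(\sigma|\theta|)\,d\sigma .$$
The function $|\theta|^{n+1}|\hat\Gamma|^2=c|\theta|^{n-3}|\hat\rho|^2$ is
bounded. Plancherel's theorem in one variable then gives
\begin{equation}\label{enw}
\|(w,\pa_tw+\dot q\Gamma)\|_\HH^2\le C\int_t^\infty\dot q^2\to0 .
\end{equation}
Since $0\le\mathcal K\le\min(\sigma r^{2-n},\sigma^{3-n})$, we also have
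$|w|\le Cr^{2-n}\log r$ for $r\ge t/2$.

We claim that
\begin{equation}\label{w0}
w_0=\ddot q\,\Psi_0+\beta_0(t)+O(t^{-3}r^{5-n})
\end{equation}
for some function $\beta_0$. If $n=3$, then $w_0=(q(t+r)-q(t))/r$ and
$\beta_0=\dot q$. If $n=5$, then
$w_0=-r^{-3}\int_0^r\sigma\ddot q(t+\sigma)\,d\sigma$ and $\beta_0=0$.

If $n=4$, write $\mathcal K=\pa_\sigma[\mathsf m(\sigma/r)]$, where
$\mathsf m(0)=0$ and $\frac{d\mathsf m}{dz}=z-\sqrt{(z^2-1)_+}$. For a suitable
constant $c_0$, the function $\mathsf m(z)-\frac12\log z-c_0$ is integrable on
$(0,\infty)$. Since
$w_0=\int_0^\infty q^{(3)}(t+\sigma)\mathsf m(\sigma/r)\,d\sigma$, we obtain
\eqref{w0} with
$$\beta_0=\int_0^\infty q^{(3)}(t+\sigma)\big(\tfrac12\log\sigma+c_0\big)d\sigma,
\qquad |\beta_0|+t|\dot\beta_0|\le Ct^{-2}\log t .$$

\smallskip
\noindent{\it Step 2: the free wave.} Let $\mu$ be a primitive of
$\beta-\beta_0$ for large $t$. If $n=3$ it is bounded. If $n=4,5$ we choose it
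to vanish at infinity, so that $|\mu|\le Ct^{-1}\log t$. Extend $\mu$ to a
$C^2$ function on $\R$ that vanishes for $t\le0$, and set
$$u_L(t,x)=\frac1{|S^{n-1}|}\int_{S^{n-1}}\dot\mu(t+x\cdot\omega)\,d\omega
=c_n\int_{-1}^1\dot\mu(t+rz)(1-z^2)^{\frac{n-3}2}dz .$$
This is a free wave. By Plancherel's theorem, its energy is a constant multiple
of $\int_\R|\widehat{\dot\mu}(\sigma)|^2|\sigma|^{3-n}d\sigma$. This is finite,
because $\dot\mu\in L^2$, and also $\mu\in L^2$ if $n=4,5$.

If $n=3$, then $u_L=(\mu(t+r)-\mu(t-r))/2r=O(r^{-1})$. If $n=4,5$, an
integration by parts gives, for $r\ge t/2$,
$$|u_L|\le\frac Cr\int_{-1}^1|\mu(t+rz)|(1-z^2)^{\frac{n-5}2}dz
\le Cr^{-\frac{n-1}2}\log^2r .$$
For $n=4$, the last inequality is obtained by treating the set $1-|z|<1/r$
separately.

For $r\le t/2$, the difference $u_L-(\beta-\beta_0)$ is $O(t^{-3}r)$ if $n=5$
and $O(t^{-3}r\log t)$ if $n=4$. If $n=3$ it is $O(t^{-3}\jb{x}^2)$, since the
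linear term in the expansion of $\dot q(t+rz)$ is odd in $z$.

Together with Step 1, this shows that
\begin{equation}\label{Wb}
\begin{aligned}
|W-\ddot q\,\Psi-\beta|&\le Ct^{-\frac52}\jb{x}^{\frac{6-n}2}&&\text{for }r\le t/2,\\
|W|&\le Cr^{-\frac{n-1}2}\log^2r&&\text{for }r\ge t/2 .
\end{aligned}
\end{equation}

\smallskip
\noindent{\it Step 3: conclusion.} From \eqref{Wb} we get (H2) and
\begin{equation}\label{Wc}
\|\jb{x}^{-4}(W-\ddot q\,\Psi-\beta)\|_2=O(t^{-5/2}).
\end{equation}
With \eqref{slow}, this gives (H1) for every $\eta>0$.

Since $\Box W=-\ddot q\Gamma$, the error $E=\Box\bar u-f(\bar u)$ is
$$E=F-f'(Q_{\bar A})(W-\ddot q\,\Psi-\beta)
-\big[f(Q_{\bar A}+W)-f(Q_{\bar A})-f'(Q_{\bar A})W\big].$$
By \eqref{tail} and \eqref{slow},
$|F|+t|\pa_tF|\le o(t^{-2})\jb{x}^{1-n}$. Take $E_2=\chi(x/t)F$ and
$E_1=E-E_2$. Then
$$\|E_2\|_2=o(t^{-2}),\qquad
\|\jb{x}E_2\|_2+t\|\jb{x}\pa_tE_2\|_2=O(t^{-3/2}).$$
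Since $\chi$ is radial, Lemma \ref{ode} and the remark preceding it give
$\langle E_2,Z_j(\bar A)\rangle=O(t^{-3})$. We also have
$\|F-E_2\|_2=O(t^{-5/2})$. By \eqref{Wc} and \eqref{W2}, it follows that
$\|E_1\|_2=O(t^{-2.14})$. So (H3) holds with $N=\frac{11}{10}$.

Finally, $\|\pa_t(Q_{\bar A}-q\Gamma)\|_2\to0$ by \eqref{tail}. Together with
\eqref{enw}, this gives the convergence of $\vec{\bar u}$. \qed

\section{Inner and outer corrections: proof of Proposition \ref{P2}}

In this section $n=3$, and all functions are even in the second and third
space variables. Constants may depend on $N$ and $\nu$ unless stated otherwise.
Note that $\dot\la=\kappa/s$ with $\kappa\le2$, and that $|y|\le Cs$ for
$|x|\le3t$. We fix
$$I=N+2,\qquad J=2I+2 .$$

\smallskip
\noindent{\it Step 1: the inner expansion.} Let $\mathcal S^\mu$ be the set of
smooth functions of $(\tau,y)$, $2\pi$-periodic in $\tau$, such that
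$|\pa_\tau^i\pa_y^\gamma U|\le C_{i,\gamma}\jb{y}^{\mu-|\gamma|}$ for all
$i,\gamma$. We look for an approximate solution
$\sum_{j=0}^J\dot\la^{2j}U_j$ of \eqref{inner}. Put
$\mathcal T_j=\mathcal T+2j(1-\frac1\nu)$. The equations are
\begin{equation}\label{Uj}
L_{\bar A(\tau)}U_j=-\mathcal T_{j-1}\big(\mathcal T_{j-1}-\tfrac1\nu\big)U_{j-1}
+\sum_{\substack{j_1+\dots+j_5=j\\ j_1,\dots,j_5<j}}U_{j_1}\cdots U_{j_5}.
\end{equation}
We claim that they can be solved with $U_j\in\mathcal S^{\mu_j}$, where
$\mu_j=2j-1+\delta(1-2^{-j})$. We know that $U_0\in\mathcal S^{-1}$. If the
claim holds up to $j-1$, the right side of \eqref{Uj} belongs to
$\mathcal S^{\mu_{j-1}}$, and $\mu_{j-1}<\mu_j-2$.

Let $H^l_\mu$ be the space with norm
$\sum_{|\gamma|\le l}\|\jb{y}^{|\gamma|-\mu-3/2}\pa^\gamma U\|_2$. For
$\mu\notin\mathbb Z$, the operator $\Delta:H^2_\mu\to H^0_{\mu-2}$ is Fredholm
\cite{Mc}. The operator $L_A$ differs from $-\Delta$ by a compact operator. By
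duality, its range consists of the functions orthogonal to all solutions of
$L_AZ=0$ in $H^0_{-1-\mu}$.

Take $\mu=\mu_j$. By Lemma \ref{chart3}, there are no such nonzero solutions if
$j\ge2$, and they are the multiples of $Z_A^\sharp$ if $j=1$. So for $j\geq2$
the operator $L_A$ is onto. For $j=1$, the map $(U,a)\mapsto L_AU+aZ_A^\sharp$
is onto, and $a=0$ whenever the image is orthogonal to $Z^\sharp_A$. By
\eqref{solv}, this is the case for the right side of \eqref{Uj}.

A smooth family of surjective operators between Hilbert spaces has a smooth
right inverse. We thus obtain $U_j$, smooth and periodic in $\tau$ with values
in $H^2_{\mu_j}$. Interior elliptic estimates on dyadic annuli show that
$U_j\in\mathcal S^{\mu_j}$, which proves the claim.

The right inverse depends only on $A$, and $\|\xi\|_{C^2}\le C\ve_0$. Hence
\begin{equation}\label{U1}
\sup_\tau\|\jb{y}^{-4}U_1\|_2\le C_0,\quad
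\text{with $C_0$ independent of $N$, $\nu$ and $\ve$.}
\end{equation}

Set $u^{(0)}=\la^{-1/2}\sum_{j=0}^J\dot\la^{2j}U_j$ and
$\mathsf e=\Box u^{(0)}-(u^{(0)})^5$. The function $\la^{5/2}\mathsf e$ is the
sum of $\dot\la^{2J+2}\mathcal T_J(\mathcal T_J-\frac1\nu)U_J$ and of terms
$-\dot\la^{2j}U_{j_1}\cdots U_{j_5}$ with $j=j_1+\dots+j_5>J$. So for
$|x|\le3t$ it is $O(s^{-2J-2}\jb{y}^{2J-1+\delta})$.

Let $\varrho=\la+|x|$. Each derivative in $t$ or $x$ costs at most a factor
$C/\varrho$. Therefore, for $|x|\le3t$,
\begin{align}
|\pa_{t,x}^\gamma u^{(0)}|&\le C\la^{\frac12-\delta}\varrho^{-1+\delta-|\gamma|},
\label{ub}\\
|\pa_{t,x}^\gamma\mathsf e|&\le Ct^{\alpha_0-2}(\varrho/t)^{2J-1}\varrho^{-|\gamma|},
\qquad\alpha_0=\nu(\tfrac12-\delta)-1+\delta .\label{eb}
\end{align}
We take $\nu$ so large that $\alpha_0>2J+1$.

\smallskip
\noindent{\it Step 2: waves that vanish to high order on the axis.} The error
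$\mathsf e$ is negligible near the soliton, but not for $|x|\sim t$. We remove
it without disturbing the inner expansion.

Let $\mathcal F^\alpha_l$ be the set of $C^l$ functions, defined for
$|x|\le3t$ and small $t>0$, such that
$$|\pa^\gamma_{t,x}\psi|\le Ct^{\alpha-l}|x|^{l-|\gamma|}\qquad\text{for }|\gamma|\le l .$$

\begin{lemma}\label{flat}
Let $l\ge2$, $\alpha>l+2$ and $h\in\mathcal F_l^{\alpha-2}$. Then there is
$\psi\in\mathcal F^\alpha_l$ such that $\Box\psi=h$ for $|x|\le2t$.
\end{lemma}

\begin{proof}
The function $\tilde h=\chi(x/t)h$, extended by zero to $t\le0$, is $C^l$. Let
$\psi_0$ be the solution of $\Box\psi_0=\tilde h$ that vanishes for $t\le0$.
Kirchhoff's formula, applied to $\pa^\gamma\psi_0$, gives
\begin{equation}\label{psi}
|\pa_{t,x}^\gamma\psi_0|\le Ct^{\alpha-|\gamma|}\qquad\text{for }|\gamma|\le l .
\end{equation}
We now remove the Taylor coefficients of $\psi_0$ at $x=0$, one degree at a
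time.

Let $0\le i<l$. Suppose that on $|x|\le3t$ the function $\psi_i$ solves
$\Box\psi_i=\tilde h$, satisfies \eqref{psi}, and is $O(|x|^i)$ as $x\to0$. Let
$H(t,x)$ be the part of degree $i$ of its Taylor expansion in $x$. Since
$\Delta\psi_i=\pa_t^2\psi_i-\tilde h$, the polynomial $H(t,\cdot)$ is harmonic.

Let $\tilde H$ be the $i$-th primitive of $H$ in $t$ that vanishes for $t\le0$.
Its coefficients are $C^l$, and their derivatives of order $j\le l$ are
$O(t_+^{\alpha-j})$. So the free wave
$$\phi(t,x)=\int_{S^2}\tilde H(t+x\cdot\omega,\omega)\,d\omega$$
satisfies \eqref{psi} for $|x|\le3t$, on a time interval four times shorter.

Expand the integrand in powers of $x\cdot\omega$. A spherical harmonic of
degree $i$ is orthogonal to $(x\cdot\omega)^j$ for $j<i$. By the Funk--Hecke
formula, the term with $j=i$ is $c_iH(t,x)$, where $c_i>0$. Thus
$\psi_{i+1}=\psi_i-\phi/c_i$ is $O(|x|^{i+1})$. By \eqref{psi} and Taylor's
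formula, $\psi=\psi_l$ belongs to $\mathcal F_l^\alpha$.
\end{proof}

\noindent{\it Step 3: the outer iteration.} Put $l_i=2J-1-4i$ and
$\alpha_i=\alpha_0+i\nu$, so that $l_I=3$. By \eqref{eb},
$$e_0:=(1-\chi(x/\la))\,\mathsf e\in\mathcal F^{\alpha_0-2}_{l_0}.$$
Suppose that $i<I$, that $e_i\in\mathcal F_{l_i}^{\alpha_i-2}$, and that
$u^{(i)}$ satisfies \eqref{ub} for $|\gamma|\le l_i$. Lemma \ref{flat} gives
$\psi^{(i)}\in\mathcal F_{l_i}^{\alpha_i}$ with $\Box\psi^{(i)}=e_i$ for
$|x|\le2t$. Set
$$u^{(i+1)}=u^{(i)}-\psi^{(i)},\qquad e_{i+1}=(u^{(i)})^5-(u^{(i+1)})^5 .$$
Then $u^{(i+1)}$ also satisfies \eqref{ub} for $|\gamma|\le l_i$. By Leibniz'
rule,
$$|\pa^\gamma e_{i+1}|\le C\la^{2-4\delta}t^{\alpha_i-l_i}|x|^{l_i-4-|\gamma|},
\qquad|\gamma|\le l_i-4 .$$
Since $\nu(1-4\delta)\ge2$, we get
$e_{i+1}\in\mathcal F_{l_{i+1}}^{\alpha_{i+1}-2}$.

We define
$$u_*=u^{(I)},\qquad e=\chi(x/\la)\,\mathsf e+\chi(x/t)\,e_I .$$
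Then (a) holds. Moreover
$$\|E\|_2=\la\|e\|_2\le C(s^{-2J-2}+t^{I\nu})\le Cs^{-N-2},$$
which is (H3) with $E_2=0$.

The function $W$ is supported in $|y|\le Cs$. Since $l_i\ge3$, the bounds on
the $U_j$ and the $\psi^{(i)}$ give
$$|W-\chi(x/t)\dot\la^2U_1|\le Cs^{-4+\delta}\jb{y}^3 .$$
This implies (H2). By \eqref{U1}, it also implies
$s^2\|\jb{y}^{-4}W\|_2\le4C_0+o(1)$. The other terms in (H1) are bounded
independently of $N$ and $\nu$, because $\tau+\kappa\log s$ is constant and
$\kappa\le2$. This proves (b).

Finally, in the region $|x|\le3t$ we have
$$\la^{\frac32}|\pa_tu_0|\le Cs^{-1}\jb{y}^{-1},\qquad
\la^{\frac32}|\nabla_{t,x}(u_*-u_0)|\le Cs^{-2+\delta}.$$
Both right sides tend to zero in $L^2(|y|\le Cs)$. The terms produced by the
cut-off $\chi(x/t)$ are controlled by \eqref{ub}, and (c) follows. \qed

\section{The non-linear problem: proof of Proposition \ref{P3}}

Let $G=\la^{\frac{n-2}2}g(t,\la y)$ and $D=\pa_s+\frac\kappa s\Lambda$.
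Equation \eqref{g} becomes
$$DG=G_1,\qquad
\big(D+\tfrac\kappa s\big)G_1=\Delta G+f(Q_{\bar A}+W+G)-f(Q_{\bar A}+W)-E .$$
The norms of $\HH$, $L^pL^{2p}$ and $L^1L^2$ are unchanged by this rescaling.
So the Cauchy theory, the energy identity and the Strichartz estimates carry
over from the original variables.

We solve backwards from a large time $S$ down to a time $s_0$ independent of
$S$. In this section $C$ depends only on the chart. The symbols $O$ and $o$
refer to $s\to\infty$. They may depend on $(\bar u,e)$ and $N$, but not on $S$.

\smallskip
\noindent{\it Step 1: decomposition.} While $G$ is small, there is a unique
small $c(s)\in\R^{1+m}$, of class $C^1$, such that
$$G=P+h,\qquad P=Q_A-Q_{\bar A},\qquad A=\bar A+c,\qquad
\langle h,\zeta_i\rangle=0\quad(0\le i\le m).$$
We write $G_1=P_1+h_1$, where
$$P_1=(\bar A^j)'\big(Z_j(A)-Z_j(\bar A)\big)
+\frac\kappa s\Big(\Lambda P+\frac{n-2}2c^0Z_0(A)\Big).$$
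The terms of order $|y|^{2-n}$ cancel in $P_1$. By \eqref{tail} and (H1),
$\|P_1\|_2\le C\eta|c|/s$ and
\begin{equation}\label{P1b}
\big\|\big(D+\tfrac\kappa s\big)P_1\big\|_2
\le C(\eta+\eta^2)\frac{|c|}{s^2}+C\eta\frac{|c'|}s .
\end{equation}
Define $\mathbf m\in\R^{1+m}$ by
$\mathbf m^j=(c^j)'-\frac{(n-2)\kappa}{2s}c^0\delta_{j0}$. Then
\begin{equation}\label{sys}
Dh=h_1-\mathbf m^jZ_j(A),\qquad
\big(D+\tfrac\kappa s\big)h_1=-L_Ah-E+R,
\end{equation}
where
\begin{align*}
R={}&-\big(D+\tfrac\kappa s\big)P_1
+\big[f(Q_A+W)-f(Q_A)-f(Q_{\bar A}+W)+f(Q_{\bar A})\big]\\
&+\big[f(Q_A+W+h)-f(Q_A+W)-f'(Q_A)h\big].
\end{align*}
Since $p>2$, the sum of the two brackets is bounded by
\begin{equation}\label{Rb}
C\big(\jb{y}^{n-6}|W|+|W|^{p-1}\big)\big(|c|\jb{y}^{2-n}+|h|\big)
+C\big(\jb{y}^{n-6}h^2+|h|^p\big).
\end{equation}
We set
$$\NN=\|(h,h_1)\|_\HH,\qquad
z^\pm=\langle h_1,Y_A\rangle\pm M_A\langle h,Y_A\rangle\in\R^K .$$

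Let $\vartheta\in(0,\frac12)$ be a small constant. For $a\in\R^K$ with
$|a|\le\vartheta S^{-N}$, we prescribe at $s=S$ the data
$$c=0,\qquad h=0,\qquad h_1=a\cdot Y_{\bar A(S)} .$$
Thus $z^\pm(S)=a$. Let $S_a\ge s_0$ be the infimum of the times down to which
the solution exists and satisfies
\begin{equation}\label{boot}
c\in\tfrac14\BB,\qquad\NN\le s^{-N},\qquad|z^-|\le\vartheta s^{-N}.
\end{equation}
In Steps 2 and 3 we work between $S_a$ and $S$.

\smallskip
\noindent{\it Step 2: parameters and remainder.} Differentiating
$\langle h,\zeta_i\rangle=0$ gives $|\mathbf m|\le C\NN$. We integrate the
equation for $c$ backwards from $S$. Since $\kappa\ge0$, the linear term in
$c^0$ has the favorable sign. Using $\kappa\le\eta\le N-1$, we obtain
\begin{equation}\label{cb}
|c|\le\frac{C}{N-1}s^{1-N},\qquad|c'|\le Cs^{-N}.
\end{equation}
Put $\Theta=\eta+(\eta+\eta^2)/(N-1)$. We combine \eqref{P1b}, \eqref{Rb} and
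\eqref{cb} with (H1), \eqref{W2} and \eqref{Wn}. This allows us to write
$R=R_1+R_2$, with
$$\|R_1\|_2\le(C\Theta+o(1))s^{-N-1},\qquad
|R_2|\le C(\jb{y}^{n-6}h^2+|h|^p).$$

Let $X$ be the norm of $h$ in $L^pL^{2p}$ on a subinterval of $[s,s+1]$. By
H\"older's inequality, the norm of $R_2$ in $L^1L^2$ is at most $C(X^2+X^p)$.
The terms $\mathbf m^jZ_j$ in $\dot H^1$, and $f'(Q_A)h$, $E$, $R_1$ in $L^2$,
are $O(s^{-N})$. The Strichartz estimate for \eqref{sys} therefore gives
$X\le O(s^{-N})+C(X^2+X^p)$. By continuity in the length of the subinterval,
\begin{equation}\label{str}
X=O(s^{-N}),\qquad\|R_2\|_{L^1L^2}=O(s^{-2N})=o(s^{-N-1}).
\end{equation}
In particular, the solution extends to $S_a$ and slightly beyond.

By Sobolev's inequality, $\|R_2\|_{2n/(n+2)}=O(s^{-2N})$ at each time. Testing
\eqref{sys} against $Y_A$ and using Lemma \ref{spec}, we find
\begin{equation}\label{z}
(z^\pm)'=\pm M_Az^\pm+o(s^{-N}).
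\end{equation}
Backward integration of the equation for $z^+$ gives
$|z^+|\le(\vartheta+o(1))s^{-N}$.

\smallskip
\noindent{\it Step 3: energy.} Let
$$\mathcal E=\tfrac12\|h_1\|_2^2+\tfrac12\langle L_Ah,h\rangle+\langle E_2,h\rangle .$$
We have $L_AZ_j(A)=0$, and
$|\pa_Af'(Q_A)|+|y\cdot\nabla f'(Q_A)|\le C\jb{y}^{-4}$. So \eqref{sys} yields
$$\Big|\mathcal E'-\langle h_1,R-E_1\rangle
+\mathbf m^j\langle E_2,Z_j(A)\rangle-\langle\pa_sE_2,h\rangle\Big|
\le C\Big(|A'|+\frac\kappa s\Big)\NN^2 .$$
Here $|A'|\le(\eta+o(1))/s$. By \eqref{tail},
$\|Z_j(A)-Z_j(\bar A)\|_2\le C|c|$ for all $j$, including $j=0$. Hence (H3) and
\eqref{cb} give $\langle E_2,Z_j(A)\rangle=o(s^{-N-1})$. By (H3) and Hardy's
inequality,
$$|\langle E_2,h\rangle|+s|\langle\pa_sE_2,h\rangle|=o(s^{-2N}).$$
We integrate from $s$ to $S$, using \eqref{str} on unit intervals and
$\mathcal E(S)=\frac12|a|^2$. The result is
$$\mathcal E(s)\le\Big(\vartheta^2+\frac{C\Theta}N+o(1)\Big)s^{-2N}.$$
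If $\eta\le\eta_0(N-1)$ and $\eta_0\le1$, then $\Theta/N\le3\eta_0$. Since
$2M_A\langle h,Y_A\rangle=z^+-z^-$, inequality \eqref{coer} gives
$$\NN^2\le C\big(\vartheta^2+\eta_0+o(1)\big)s^{-2N}.$$
We fix $\vartheta$ and $\eta_0$ small, and then $s_0$ large. By this estimate
and \eqref{cb}, the first two conditions in \eqref{boot} hold strictly on
$[S_a,S]$.

\smallskip
\noindent{\it Step 4: conclusion.} Suppose that $S_a>s_0$ for every $a$. Then
$|z^-(S_a)|=\vartheta S_a^{-N}$. By \eqref{z} and $M_A\ge\mu_0$, the derivative
of $s^{2N}|z^-|^2$ is bounded above by a negative constant whenever
$s^N|z^-|$ is close to $\vartheta$. Hence $S_a$ depends continuously on $a$,
and $S_a=S$ if $|a|=\vartheta S^{-N}$. The map
$$a\mapsto(S_a/S)^Nz^-(S_a)$$
is then a retraction of a closed ball of $\R^K$ onto its boundary. This
contradicts Brouwer's theorem.

So for each $S$ there is a solution $g_S$ that satisfies \eqref{boot},
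\eqref{cb} and \eqref{str} on $[s_0,S]$. It obeys the estimate of Proposition
\ref{P3}, uniformly in $S$. Along a sequence $S\to\infty$, the $g_S$ converge
in $C_tL^2_{\rm loc}$ and weakly in $L^pL^{2p}$ on compact time intervals, and
$\vec g_S(t)$ converges weakly in $\HH$ for each $t$. The nonlinear terms then
converge in $L^1_{\rm loc}$.

The limit $g$ satisfies the same estimate and solves \eqref{g} in the sense of
distributions. The right side of \eqref{g} lies in $L^1_{\rm loc}L^2$, so
$\vec g$ is continuous in $\HH$. \qed

\end{document}
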